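\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Miyaoka's inequality for smooth spheres]{Miyaoka's inequality for smoothly embedded spheres in elliptic surfaces}
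\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Miyaoka's bound for disjoint ADE configurations of rational curves on a minimal K\"ahler surface of Kodaira dimension zero or one remains true when the curves are replaced by smoothly embedded spheres. In particular, the largest number of disjoint smoothly embedded $(-2)$-spheres in the elliptic surface $E(n)$, $n\geq2$, is exactly $8n$. For elliptic surfaces with $p_g>0$, we extend the inequality to smoothly embedded neighborhoods of singular fibers whose fiber class is not torsion. For example, the K3 surface contains $24$, but not $25$, disjoint homologically essential fishtail neighborhoods. The proofs estimate the energy of instantons whose rank tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{ADE plumbing} $Z$ is a plumbing of disk bundles of Euler number $-2$ over spheres, arranged along a Dynkin diagram of type $A_\ell$, $D_\ell$ or $E_\ell$. Its boundary is $S^3/\Gamma$ for a finite group $\Gamma\subset\mathrm{SU}(2)$. Writing $e$ for the Euler characteristic, we put
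\[
\delta(Z):=e(Z)-\frac1{|\Gamma|}=\ell+1-\frac1{|\Gamma|}.
\]
If $Z_1,\dots,Z_k$ are disjoint ADE plumbings in a closed $4$-manifold $X$, then collapsing each of them to a point produces an orbifold with orbifold Euler characteristic
\[
e_{\mathrm{orb}}=e(X)-\sum_i\delta(Z_i).
\]
For complex curves, the orbifold Bogomolov--Miyaoka--Yau (BMY) inequality takes the following form.

\begin{theorem}[{\cite{Miy84}}]\label{thm:miyaoka}
Let $X$ be a minimal projective surface of nonnegative Kodaira dimension, and let $Z_1,\dots,Z_k$ be regular neighborhoods of disjoint ADE configurations of smooth rational curves. Then
\begin{equation}\label{eq:miyaoka}
\sum_i\delta(Z_i)\leq e(X)-\tfrac13K_X^2.
\end{equation}
\end{theorem}

Since $K_X^2=2e(X)+3\sigma(X)$, both sides of \eqref{eq:miyaoka} are topological. This leads to the following problem.

\begin{question}\label{q:smooth}
Does \eqref{eq:miyaoka} hold for all disjoint smoothly embedded ADE plumbings in $X$? In particular, how many disjoint smoothly embedded spheres of self-intersection $-2$ can $X$ contain?
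\end{question}

The first part is an instance of Koll\'ar's question of whether BMY inequalities have a topological explanation \cite{Kol08}. The second part was taken up by Ruberman \cite{Rub96}. He proved that Nikulin's maximum of sixteen disjoint rational curves on a K3 surface \cite{Nik75} is also the maximum for smooth spheres. For the simply connected elliptic surface $E(n)$ with a section and Euler characteristic $12n$, Theorem \ref{thm:miyaoka} allows $8n$ disjoint $(-2)$-curves, whereas the intersection form contains $10n-2$ orthogonal classes of square $-2$. We know of no earlier sharp bound for smooth spheres when $n\geq3$.

In the symplectic category, Jo and Park recently proved the following.

\begin{theorem}[{\cite{JP26}}]\label{thm:JP}
A closed symplectic $4$-orbifold with isolated singularities and rationally trivial canonical class satisfies $e_{\mathrm{orb}}\geq0$.
\end{theorem}

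Their proof needs both the symplectic form and the vanishing of the canonical class. Our first main result answers Question \ref{q:smooth} for Kodaira dimensions zero and one, where $K_X^2=0$, with no symplectic hypothesis on the spheres. All embeddings of $4$-manifolds are smooth and preserve orientation.

\begin{theorem}\label{thm:main}
Let $X$ be a minimal compact K\"ahler surface of Kodaira dimension $0$ or $1$, and let $Z_1,\dots,Z_k\subset X$ be disjoint smoothly embedded ADE plumbings. Then
\[
\sum_i\delta(Z_i)\leq e(X).
\]
Equivalently, $e_{\mathrm{orb}}\geq0$.
\end{theorem}

Our second main result allows neighborhoods of singular fibers as well. By an \emph{elliptic surface} we mean a compact complex surface $X$ with a relatively minimal elliptic fibration and $e(X)>0$. A \emph{fiber neighborhood} is the preimage of a small disk under an elliptic fibration, where the central fiber is singular and not multiple. For a nodal fiber it is called a \emph{fishtail neighborhood}; this is the regular neighborhood of an immersed sphere with one positive double point and homological self-intersection zero. An embedding of a fiber neighborhood in $X$ is \emph{essential} if the class of its regular fiber is nonzero in $H_2(X;\Q)$.

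\begin{theorem}\label{thm:fibers}
Let $X$ be an elliptic surface with $p_g(X)>0$. Let $Z_1,\dots,Z_k$ be ADE plumbings and $W_1,\dots,W_l$ fiber neighborhoods, all smoothly and disjointly embedded in $X$. If every $W_j$ is essential, then
\[
\sum_i\delta(Z_i)+\sum_je(W_j)\leq e(X).
\]
\end{theorem}

The $W_j$ need not be related to the elliptic fibration of $X$, or to one another. Their fiber classes may also coincide, so the intersection form does not bound their number at all. The two theorems give exact answers to the corresponding counting problems.

\begin{corollary}\label{cor:count}
Let $X$ be an elliptic surface of nonnegative Kodaira dimension.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The largest number of disjoint smoothly embedded spheres of self-intersection $-2$ in $X$ is $2e(X)/3$.
\item If $p_g(X)>0$, the largest number of disjoint essential fishtail neighborhoods in $X$ is $e(X)$.
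\end{enumerate}
For $X=E(n)$ with $n\geq2$, these numbers are $8n$ and $12n$.
\end{corollary}

Part (b) fails for inessential embeddings and for rational surfaces; see Remark \ref{rmk:hypotheses}.

\subsection*{Outline of the proofs}
The strategy resembles that of \cite{JP26}, which has two ingredients. First, gauge theory, in the form of Bauer's theorem \cite{Bau08}, gives a lower bound for $e_{\mathrm{orb}}$ that is the same for all finite covers, while $e_{\mathrm{orb}}$ is multiplied by the degree. Second, lattice data are carried over to a projective surface, where a theorem of algebraic geometry can be applied.

Bauer's theorem is not available here, and the orbifold may have no covers. However, a covering of degree $N$ by a manifold determines a flat bundle of rank $N$ whose isotropy representations are multiples of the regular representation. Rather than coverings, we use bundles of rank $N$ that imitate these near the singular points but need not be flat. The same exchange of coverings for bundles underlies Gromov's $K$-area \cite{Gro96}.

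For a large prime $N$, we choose a class $w\in H^2(X;\Z)$ adapted to the plumbings. We then change the complex structure so that $X$ is projective and $w$ is algebraic. Bridgeland's theorem on stable sheaves \cite{Bri98} shows that a rank $N$ instanton invariant of Kronheimer \cite{Kro05} is nonzero. Hence every metric on $X$ admits an instanton with first Chern class $w$ and energy less than $Ne(X)/24$. On the other hand, the index formula of Kronheimer and Nakajima \cite{KN90} shows that, for suitable metrics, each $Z_i$ absorbs energy at least $N\delta(Z_i)/24-O(1/N)$. Thus $Ne_{\mathrm{orb}}$ is bounded below independently of $N$, and Theorem \ref{thm:main} follows. Comparing the total energy with local contributions at quotient singularities is an idea that goes back to Fintushel and Stern \cite{FS85}.

For Theorem \ref{thm:fibers}, we show that each essential fishtail neighborhood absorbs energy at least $(N^2-1)/(24N)$. The constant comes from an index computation on the rational elliptic surface, using a covering of degree $N^2$ of its smooth fibers.

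\vspace{2mm}
Question \ref{q:smooth} remains open for surfaces of general type. There the instantons that we count would have energy about $N(e(X)+K_X^2)/24$, which is too large to give \eqref{eq:miyaoka}. We also do not know the answer to the following.

\begin{question}
Does Theorem \ref{thm:fibers} hold for every smooth $4$-manifold homeomorphic to $E(n)$, $n\geq2$, with nonzero Seiberg--Witten invariant?
\end{question}

Section \ref{sec:prelim} states the results that we quote. Sections \ref{sec:main}, \ref{sec:fibers} and \ref{sec:count} contain the proofs of Theorem \ref{thm:main}, Theorem \ref{thm:fibers} and Corollary \ref{cor:count}, in that order.

\section{Preliminaries}\label{sec:prelim}

\subsection{Instantons of higher rank}\label{subsec:instantons}
We follow \cite{Kro05}; see also \cite[Section 2.1]{DX20}. Let $E$ be a Hermitian bundle of rank $N$ over an oriented Riemannian $4$-manifold. We consider unitary connections $A$ that induce a fixed connection on $\det E$, modulo gauge transformations of determinant one. Let $\ad E$ be the bundle of trace-free skew-Hermitian endomorphisms, and let $F_A$ be the \emph{trace-free part} of the curvature. The \emph{energy} and the \emph{charge} of $A$ are
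\[
\En(A):=\frac1{8\pi^2}\int|F_A|^2,\qquad \kappa(A):=\frac1{8\pi^2}\int\tr(F_A\wedge F_A).
\]
They are related by
\begin{equation}\label{eq:energy}
\En(A)=\kappa(A)+\frac1{4\pi^2}\|F_A^+\|_{L^2}^2.
\end{equation}
An \emph{instanton} is a connection of finite energy with $F_A^+=0$. A connection is \emph{irreducible} if $\ad E$ has no nonzero parallel section. On a closed manifold $X$, the charge is
\[
\kappa(E)=c_2(E)-\frac{N-1}{2N}c_1(E)^2=-\frac1{2N}p_1(\ad E).
\]
For any Euclidean bundle $\mathcal W$ with connection over $X$, the operator $d^*\oplus d^+$ on $\mathcal W$-valued $1$-forms has index
\begin{equation}\label{eq:index}
-2p_1(\mathcal W)-\tfrac12\operatorname{rank}(\mathcal W)\bigl(e(X)+\sigma(X)\bigr)
\end{equation}
by \cite{AHS78}. We write $\ind A$ for the index of this operator when $\mathcal W=\ad E$.

We also use the equations $F_A^++V_\omega(A)=0$, where $V_\omega$ is a holonomy perturbation \cite[Section 3]{Kro05}. The parameter $\omega$ lies in a Banach space, $V_\omega$ is linear in $\omega$, and $|V_\omega(A)|$ is bounded pointwise by a constant times $\|\omega\|$, independently of $A$. We say that $\omega$ is \emph{supported in} a compact set $K$ if all the loops and forms defining $V_\omega$ lie in $K$. Then $V_\omega(A)$ vanishes outside $K$ and depends only on $A|_K$. Two standard facts about these equations will be needed.

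\begin{enumerate}[label=\textup{(\Roman*)},leftmargin=2.5em]
\item\label{fact:compact} \emph{Compactness} \cite[Section 3]{Kro05}. A sequence of solutions of bounded energy has a subsequence that converges, modulo gauge and away from finitely many points, to a solution on a bundle with the same determinant. The energy of the limit is at most the lower limit of the energies. By a diagonal argument, this also applies to solutions defined on an exhaustion of a noncompact manifold, when $\omega$ has compact support.
\item\label{fact:ends} \emph{Cylindrical ends} \cite[Chapters 3--5]{Don02}, \cite[Section 3]{Kro05}, \cite[Section 6]{DX20}. Suppose that the manifold has a cylindrical end $[0,\infty)\times Y$, and that $H^*(Y;\ad\alpha)=0$ for every projectively flat connection $\alpha$ on $E|_Y$. Let $K$ be a compact connected submanifold of codimension zero, and let $\omega$ be supported in $K$. Then every solution $A$ of finite energy converges exponentially to such an $\alpha$. The index $\ind A$ is defined on $L^2$ spaces, and such indices add under gluing along ends. For a dense set of $\omega$ supported in $K$, every solution of finite energy that is irreducible on $K$ is regular, and hence has $\ind A\geq0$.
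\end{enumerate}

In the last assertion, perturbing on $K$ is enough: an element of the cokernel of the parametrized equation vanishes on $K$, and then everywhere by unique continuation.

\begin{theorem}[{\cite{Kro05}}]\label{thm:kronheimer}
Let $X$ be a closed, connected, oriented $4$-manifold with $b^+(X)\geq2$. Let $E\to X$ be a Hermitian bundle of odd rank $N$. Suppose that $c_1(E)$ takes a value prime to $N$ on some integral homology class, and that
\begin{equation}\label{eq:dimzero}
4N\kappa(E)=\tfrac12(N^2-1)\bigl(e(X)+\sigma(X)\bigr).
\end{equation}
For a generic metric and a small generic holonomy perturbation, the solutions on $E$ form a finite set of irreducible regular points. Their signed count $q(X,E)$ is independent of these choices.
\end{theorem}

We use the invariant in the following way.

\begin{lemma}\label{lem:existence}
Suppose that $q(X,E)\neq0$. Let $g$ be any metric on $X$ and $\omega$ a holonomy perturbation. Consider connections on rank $N$ bundles with determinant $\det E$ and charge at most $\kappa(E)$. Assume either that $\omega=0$, or that no such connection is a reducible solution for $(g,s\omega)$ with $0\leq s\leq1$. Then some such connection is a solution for $(g,\omega)$.
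\end{lemma}

\begin{proof}
Suppose not. By compactness, there is no such solution for pairs near $(g,\omega)$ either. If $\omega=0$, this already gives $q(X,E)=0$.

Otherwise, compactness also excludes reducible solutions near the segment $(g,s\omega)$. Choose a generic path near this segment, starting at a pair that computes $q(X,E)$. Bundles of smaller charge have index at most $-4N$, so they carry no solutions along the path. The solutions on $E$ therefore form a compact oriented $1$-dimensional cobordism to the empty set. Again $q(X,E)=0$, a contradiction.
\end{proof}

\subsection{ALE spaces}
Let $Z$ be an ADE plumbing with group $\Gamma$, and let $M$ be its interior. The intersection form on $H^2(M;\R)\cong H^2_c(M;\R)$ is negative definite, and we write $\|x\|^2:=-x\cdot x$.

\begin{theorem}[{\cite{Kro89,KN90}}]\label{thm:KN}
The oriented manifold $M$ carries a complete hyperk\"ahler metric asymptotic to $\C^2/\Gamma$. Every class in $H^2(M;\R)$ has a closed, anti-self-dual, square integrable representative. Moreover:
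\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\mathcal V$ be a Hermitian bundle of rank $r$ with a unitary connection whose full curvature is anti-self-dual and square integrable. Then the connection is asymptotic to a flat one, given by a representation $\varrho$ of $\Gamma$. The space of square integrable harmonic spinors with values in $\mathcal V$ has dimension
\[
d(\mathcal V)=-\int_M\ch_2(\mathcal V)-\frac{r\,\delta(Z)}{12}+\frac1{|\Gamma|}\sum_{\gamma\neq1}\frac{\tr\varrho(\gamma)}{2-\tr\gamma}.
\]
\item There is such a bundle $\mathcal R$, the tautological bundle, for which $\varrho$ is the regular representation and $d(\mathcal R\otimes\mathcal R^*)=0$.
\end{enumerate}
\end{theorem}

In the index formula of \cite{KN90} we have substituted $\int_M\hat A=\delta(Z)/12$. This follows from the Gauss--Bonnet theorem, because the Pontryagin form of a hyperk\"ahler metric is $-2$ times its Euler form. The vanishing in (b) is the rigidity of $\mathcal R$, which is the instanton whose ADHM data have $V=0$.

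\subsection{Elliptic surfaces}
Let $\pi:X\to\Sigma$ be an elliptic surface. We write $f$ for the class of a regular fiber and $\chi:=\chi(\mathcal O_X)$. Then $X$ is K\"ahler, and
\[
e(X)=12\chi,\qquad \sigma(X)=-8\chi,\qquad b^+(X)=2p_g(X)+1;
\]
see \cite{BHPV04,FM94}. Condition \eqref{eq:dimzero} thus says that $\kappa(E)$ equals
\begin{equation}\label{eq:kappaN}
\kappa_N:=\frac{(N^2-1)\chi}{2N}=\frac{N^2-1}{24N}\,e(X).
\end{equation}
The next theorem allows multiple fibers and a base of any genus.

\begin{theorem}[{\cite[Theorem 1.1]{Bri98}}]\label{thm:bridgeland}
Let $X$ be a projective elliptic surface. Let $N\geq2$, let $w$ be a divisor class with $w\cdot f$ prime to $N$, and let $c\in\Z$ satisfy
\[
2Nc-(N-1)w^2-(N^2-1)\chi\geq0.
\]
There is a polarization for which every $\mu$-semistable torsion-free sheaf of rank $N$ with $c_1=w$ and $c_2=c$ is $\mu$-stable and has stable restriction to a general fiber. The moduli space of these sheaves is projective and nonempty.
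\end{theorem}

Finally, we recall two facts on deformations of elliptic fibrations.

\begin{theorem}[{\cite{Moi77}, \cite[Section 8.3]{GS99}}]\label{thm:moishezon}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The fibration of a fiber neighborhood $W$ can be perturbed to one with $e(W)$ nodal fibers and no other singular fibers. Hence $W$ contains $e(W)$ disjoint fishtail neighborhoods, whose regular fibers are homologous to that of $W$.
\item The oriented diffeomorphism type of an elliptic surface is determined by its Euler characteristic, the genus of the base, and the multiplicities of the multiple fibers.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Until the final proof of this section, $X$ is an elliptic surface with $p_g(X)>0$. We first show that every class of nonzero fiber degree can be made algebraic. The construction is Kodaira's regluing by translations in the fibers; compare \cite[Chapter V]{BHPV04}.

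\begin{lemma}\label{lem:algebraic}
Let $w\in H^2(X;\Z)$ satisfy $w\cdot f\neq0$. The oriented smooth manifold $X$ has a projective complex structure for which $\pi$ is a relatively minimal elliptic fibration and $w$ is a divisor class.
\end{lemma}

\begin{proof}
Choose a coordinate disk $\Delta=\{|z|<2\}\subset\Sigma$ of regular values. Then $\pi^{-1}(\Delta)$ is the quotient of $\Delta\times\C$ by a holomorphically varying lattice; let $\zeta$ be the coordinate on $\C$. A holomorphic $2$-form $\eta$ on $X$ restricts to $h_\eta(z)\,dz\wedge d\zeta$, and $\eta$ is determined by the function $h_\eta$.

Let $u(z)$ be a Laurent polynomial. Let $\beta$ be a smooth function on $\Delta$ that equals $0$ for $|z|\leq1/2$ and $1$ for $|z|\geq1$. The map
\[
\Phi(z,\zeta):=(z,\zeta+\beta(z)u(z))
\]
is a diffeomorphism of $\pi^{-1}(\Delta)$, and it is holomorphic over $|z|>1$. Replacing the complex structure on $\pi^{-1}(\Delta)$ by its pullback under $\Phi$ therefore defines a complex structure $J'$ on $X$. The map $\pi$ remains a relatively minimal elliptic fibration.

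Replacing $\eta$ by $\Phi^*\eta$ over $\Delta$ gives the $J'$-holomorphic form
\[
\eta'=\eta+\pi^*(h_\eta u\,dz\wedge d\beta).
\]
Since $p_g$ is determined by $b^+$, every $J'$-holomorphic $2$-form arises in this way. By Stokes' theorem,
\[
[\eta']\cdot w=[\eta]\cdot w-(w\cdot f)\oint_{|z|=1}h_\eta u\,dz .
\]
As $u$ varies, the contour integrals form a vector space of linear functions of $\eta$ that contains all Taylor coefficients of $h_\eta$. They therefore exhaust the dual of $H^{2,0}(X)$. So we can choose $u$ with $[\eta']\cdot w=0$ for all $\eta$.

Then $w$ has type $(1,1)$ for $J'$, and is the first Chern class of a holomorphic line bundle. The same is true of $w+mf$ for every integer $m$, and $(w+mf)^2>0$ for suitable $m$. Hence $(X,J')$ is projective \cite[Theorem IV.6.2]{BHPV04}.
\end{proof}

We can now prove the required nonvanishing. For K3 surfaces, a computation of this kind was carried out by Kronheimer \cite{Kro05}. Daemi and Xie studied the rank three invariants of $E(n)$ in \cite{DX20}.

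\begin{proposition}\label{prop:nonvanishing}
Let $N$ be an odd prime, and let $w\in H^2(X;\Z)$ satisfy
\[
w\cdot f\not\equiv0,\qquad w^2\equiv-\chi\pmod N.
\]
Then there is a Hermitian bundle $E$ of rank $N$ with $c_1(E)=w$ and $\kappa(E)=\kappa_N$, and $q(X,E)\neq0$.
\end{proposition}

\begin{proof}
The integer $(N-1)w^2+(N^2-1)\chi$ is even and divisible by $N$; write it as $2Nc$. The bundle $E$ with $c_1=w$ and $c_2=c$ has charge $\kappa_N$. By Lemma \ref{lem:algebraic}, we may assume that $X$ is projective and that $w$ is a divisor class. Fix the polarization given by Theorem \ref{thm:bridgeland} and a K\"ahler metric in its class.

Let $\mathcal F$ be a $\mu$-semistable torsion-free sheaf of rank $N$ with $c_1=w$ and $c_2\leq c$. Applying Theorem \ref{thm:bridgeland} to a subsheaf of colength $c-c_2(\mathcal F)$, we see that $\mathcal F$ is $\mu$-stable and has stable restriction to a general fiber. The same then holds for the vector bundle $\mathcal G:=\mathcal F^{**}$.

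On a general fiber, $\mathcal G$ is simple and $K_X$ is trivial. Hence neither $\End_0\mathcal G$ nor $\End_0\mathcal G\otimes K_X$ has a nonzero section, where $\End_0$ denotes trace-free endomorphisms. Serre duality and Riemann--Roch give
\[
h^0(\End_0\mathcal G)=h^2(\End_0\mathcal G)=0,\qquad h^1(\End_0\mathcal G)=2N\bigl(c_2(\mathcal G)-c\bigr).
\]
Since $c_2(\mathcal G)\leq c_2(\mathcal F)\leq c$, we conclude that $\mathcal F=\mathcal G$, that $c_2(\mathcal F)=c$, and that $\End_0\mathcal F$ has no cohomology.

By Theorem \ref{thm:bridgeland}, such sheaves exist. Fix the determinant of one of them. The sheaves with this determinant form a nonempty projective scheme with zero tangent spaces, hence a finite set.

Instantons correspond to $\mu$-polystable bundles \cite{Don85,UY86}. So the instantons with this determinant and charge at most $\kappa_N$ form a nonempty finite set, and all of them are irreducible, regular, and defined on $E$. By compactness and the implicit function theorem, $q(X,E)$ is their signed count. On a K\"ahler surface, the operator $d_A^*\oplus d_A^+$ is homotopic to the complex linear operator $\bar\partial_A^*\oplus\bar\partial_A$, and the two are identified at instantons. This orients the determinant line over the connected space of connections, and with this orientation every regular instanton counts positively; compare \cite{Don87}. Thus all the signs agree, and $q(X,E)\neq0$.
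\end{proof}

Next, we show that the hypotheses on $w$ leave its restriction to the plumbings free modulo $N$. We identify homology with cohomology by Poincar\'e duality, and put $\Lambda:=H^2(X;\Z)/\mathrm{torsion}$.

\begin{lemma}\label{lem:choice}
Let $R\subset\Lambda$ be a negative definite sublattice, and let $f_0,\dots,f_m\in\Lambda$ be nonzero classes of square zero. For every sufficiently large prime $N$ and every homomorphism $v:R\to\Z$, there is a class $w\in H^2(X;\Z)$ such that
\[
w|_R\equiv v,\qquad w^2\equiv-\chi,\qquad w\cdot f_j\not\equiv0\quad(0\leq j\leq m)\pmod N.
\]
\end{lemma}

\begin{proof}
For large $N$, the image $R_N$ of $R$ in $\Lambda/N\Lambda$ is nondegenerate and has dimension $\operatorname{rank}R$. Its orthogonal complement $S$ is then nondegenerate, of dimension $s\geq b^+(X)\geq3$. No $f_j$ lies in $R\otimes\Q$, because $R$ is definite. So for large $N$, no $f_j$ lies in $R_N$, and pairing with $f_j$ is a nonzero linear function on $S$.

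Let $w_0\in R_N$ be the element that induces $v$ modulo $N$. We need a vector $u\in S$ on the quadric $u^2=-\chi-w_0^2$ that avoids the $m+1$ affine hyperplanes $(w_0+u)\cdot f_j=0$. Since $s\geq3$, the standard count of points on a quadric over a finite field shows that this quadric has at least $N^{s-1}-N^{s-2}$ points. The quadratic form does not vanish identically on any linear hyperplane of $S$, so each affine hyperplane contains at most $2N^{s-2}$ of these points. Hence $u$ exists once $N>2m+3$. Take $w$ to be an integral lift of $w_0+u$.
\end{proof}

The following estimate is where the number $\delta(Z)$ enters.

\begin{lemma}\label{lem:ale}
Let $Z$ be an ADE plumbing, and give its interior $M$ the metric of Theorem \ref{thm:KN}. There is a constant $C_Z$ with the following property. For every $N$ there is a class $v_N\in H^2(M;\Z)$ such that every instanton $A$ on a rank $N$ bundle $E\to M$ with $c_1(E)\equiv v_N\pmod N$ satisfies
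\[
\En(A)\geq\frac{N\delta(Z)}{24}-\frac{C_Z}{N}.
\]
\end{lemma}

\begin{proof}
Put $b_0:=c_1(\mathcal R)/|\Gamma|$, and let $v_N$ be an integral class nearest to $Nb_0$. Then $\frac12\|v_N-Nb_0\|^2$ is bounded by a constant $C_Z$ independent of $N$.

Tensoring $E$ with a line bundle does not change $F_A$, and neither does changing the connection on $\det E$. We may therefore assume that $c_1(E)=v_N$ and that the full curvature of $A$ is anti-self-dual and square integrable.

Put $b:=c_1(E)/N$. The tensor product of any representation with the regular representation has trace zero at every $\gamma\neq1$. Applied to $E\otimes\mathcal R^*$, Theorem \ref{thm:KN}(a) therefore gives
\begin{equation}\label{eq:dirac}
0\leq\frac{d(E\otimes\mathcal R^*)}{N|\Gamma|}=\frac{\kappa(A)}{N}+\frac{\kappa(\mathcal R)}{|\Gamma|}+\frac12\|b-b_0\|^2-\frac{\delta(Z)}{12}.
\end{equation}
The equality in \eqref{eq:dirac} is also valid with $\mathcal R$ in place of $E$. Together with Theorem \ref{thm:KN}(b), this shows that $\kappa(\mathcal R)/|\Gamma|=\delta(Z)/24$. Substituting into \eqref{eq:dirac}, we obtain
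\[
\En(A)=\kappa(A)\geq\frac{N\delta(Z)}{24}-\frac{\|v_N-Nb_0\|^2}{2N}\geq\frac{N\delta(Z)}{24}-\frac{C_Z}{N}.\qedhere
\]
\end{proof}

It remains to compare the two estimates and to dispose of the other surfaces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $X$ is an elliptic surface with $p_g(X)>0$. Since all K3 surfaces are diffeomorphic, this includes the K3 case. The spheres of the plumbings span a negative definite lattice $R=\bigoplus_iH_2(Z_i;\Z)\subset\Lambda$. Let $N$ be a large prime. Lemma \ref{lem:choice}, with $f_0=f$ and $m=0$, gives a class $w$ that satisfies the hypotheses of Proposition \ref{prop:nonvanishing} and restricts modulo $N$, on each $Z_i$, to the class $v_N$ of Lemma \ref{lem:ale}.

Let $M_i$ be the interior of $Z_i$, with its hyperk\"ahler metric, and exhaust it by compact sets $M_i^\nu$, $\nu=1,2,\dots$. Choose a metric $g_\nu$ on $X$ that agrees with the hyperk\"ahler metric on every $M_i^\nu$. By Proposition \ref{prop:nonvanishing} and Lemma \ref{lem:existence}, there is an instanton $A_\nu$ for $g_\nu$ with first Chern class $w$ and energy at most $\kappa_N$.

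By \ref{fact:compact}, a subsequence converges on each $M_i$ to an instanton $B_i$ with first Chern class $w|_{M_i}$. The $M_i$ are disjoint, so $\sum_i\En(B_i)\leq\kappa_N$. Now Lemma \ref{lem:ale} and \eqref{eq:kappaN} give
\[
\frac N{24}\sum_i\delta(Z_i)-\frac1N\sum_iC_{Z_i}\leq\frac{N^2-1}{24N}\,e(X).
\]
Dividing by $N$ and letting $N\to\infty$ proves the theorem in this case.

By the classification of surfaces \cite{BHPV04}, three cases remain.

If $e(X)=0$, then $X$ is finitely covered by a torus bundle over a surface of positive genus. So $X$ is aspherical and contains no sphere of nonzero self-intersection.

If $X$ is an Enriques surface, each $Z_i$ lifts to two disjoint copies in the K3 double cover. The inequality for $X$ follows from the inequality for the cover.

Finally, suppose that $X$ has Kodaira dimension one, with $e(X)>0$ and $p_g(X)=0$. Then $e(X)=12$, the lattice $\Lambda$ has signature $(1,9)$, and $K_X$ is a nonzero class of square zero in $\Lambda$. Let $C$ be the class of a smoothly embedded $(-2)$-sphere. The reflection in $C$ is induced by an orientation-preserving diffeomorphism \cite{FM88}, and every such diffeomorphism sends $K_X$ to $\pm K_X$ in $\Lambda$ \cite{FM97}. Since $C$ is not proportional to $K_X$, this forces $C\cdot K_X=0$. Hence $R$ injects into $(K_X^\perp/\Z K_X)\otimes\Q$, which has dimension $8$. A plumbing of $\ell$ spheres has $\delta\leq3\ell/2$, so $\sum_i\delta(Z_i)\leq12$.
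\end{proof}

\section{Proof of Theorem \ref{thm:fibers}}\label{sec:fibers}

Let $W$ be a fishtail neighborhood with regular fiber $F$ and boundary $Y$. Let $W^+$ be obtained from $W$ by attaching a cylindrical end $[0,\infty)\times Y$. Throughout this section, $N$ is an odd prime, and we consider bundles of rank $N$ whose first Chern class is a fixed $w\in H^2(W;\Z)$ with $w\cdot F\not\equiv0\pmod N$.

The manifold $Y$ is a torus bundle over the circle, with
\[
\pi_1(Y)=\langle a,b,t\mid [a,b]=[a,t]=1,\ tbt^{-1}=ab\rangle\subset\Z^2\rtimes\mathrm{SL}(2,\Z).
\]
Here $a$ and $b$ generate $\pi_1(F)$, the loop $a$ is the vanishing cycle, and $t$ is the boundary of a section of $W$. The homomorphism $\pi_1(Y)\to\Z$ that sends $b$ to $1$ and $a,t$ to $0$ extends over $\pi_1(W)$. Its Poincar\'e dual in $Y$ is the torus spanned by $a$ and $t$, so this torus is null-homologous in $W$.

The group $\Z^2\rtimes\mathrm{SL}(2,\Z)$ acts on $\Z^2/N\Z^2$ by affine maps. Let $\mathbb V$ be its representation on the real functions on $\Z^2/N\Z^2$ with sum zero. Geometrically, $\mathbb V\oplus\R$ is the flat bundle determined by multiplication by $N$ in the fibers, a covering of degree $N^2$. The restriction of $\mathbb V\otimes\C$ to $\Z^2$ is a sum of nontrivial characters, so $H^*(F;\mathbb V)=0$. By the Leray--Serre spectral sequence, the cohomology with coefficients in $\mathbb V$ of any torus bundle with a section also vanishes.

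We begin by identifying the flat connections on $Y$.

\begin{lemma}\label{lem:flat}
Every projectively flat connection $\alpha$ on $Y$ with first Chern class $w|_Y$ satisfies $\ad\alpha\cong\mathbb V$. In particular, $\alpha$ is irreducible and $H^*(Y;\ad\alpha)=0$.
\end{lemma}

\begin{proof}
Lift the projective holonomies of $a,b,t$ to matrices $\mathsf A,\mathsf B,\mathsf T\in\mathrm U(N)$. The commutator of the lifts on a torus is determined by the value of $w$ on that torus modulo $N$. Hence
\[
\mathsf{AB}=\xi\,\mathsf{BA},\qquad \mathsf{AT}=\mathsf{TA},\qquad \mathsf{TBT}^{-1}=\lambda\,\mathsf{AB},
\]
where $\xi$ is a primitive $N$-th root of unity and $\lambda$ is a scalar.

The matrices $\mathsf A^i\mathsf B^j$, $0\leq i,j<N$, are simultaneous eigenvectors for conjugation by $\mathsf A$ and $\mathsf B$. They realize each character of $\Z^2/N\Z^2$ once, so they form a basis of $\End(\C^N)$. It follows that $\mathsf A^N$ and $\mathsf B^N$ are scalars, and we rescale so that both equal $1$. Since $N$ is odd, $(\mathsf{AB})^N=1$, and so $\lambda^N=1$. Thus $\mathsf T^N$ commutes with $\mathsf A$ and $\mathsf B$, and is also a scalar.

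Consequently, $t^N$ acts trivially on $\End(\C^N)$, while $t$ fixes each $\mathsf A^i$ and permutes the remaining eigenlines in orbits of length $N$. These properties determine the representation of $\pi_1(Y)$ up to isomorphism. The complex functions on $\Z^2/N\Z^2$ have the same properties, as one sees in the basis of characters. Removing the trivial summand gives $\ad\alpha\otimes\C\cong\mathbb V\otimes\C$, and hence $\ad\alpha\cong\mathbb V$.
\end{proof}

This lets us compute the index on $W^+$ from a closed manifold.

\begin{lemma}\label{lem:fishtail_index}
Let $A$ be a connection on $W^+$ with first Chern class $w$ that converges exponentially to a projectively flat connection on $Y$. Then
\[
\ind A=4N\kappa(A)-\frac{N^2-1}{6}.
\]
\end{lemma}

\begin{proof}
Cutting off changes neither side, so we may assume that $A$ is projectively flat far out on the end. Take a fibration of the rational elliptic surface $E(1)$ with a section and twelve nodal fibers. It decomposes $E(1)$ into twelve copies of $W$ and a torus bundle $P$ over a sphere with twelve holes. The section identifies $\pi_1(P)$ with a semidirect product, so $\mathbb V$ defines a flat bundle on $P$.

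By Lemma \ref{lem:flat}, this flat bundle can be glued to twelve copies of the adjoint bundle of $A$. The result is a Euclidean bundle $\mathcal W\to E(1)$ of rank $N^2-1$, with $p_1(\mathcal W)=-24N\kappa(A)$. Since $e(E(1))+\sigma(E(1))=4$, formula \eqref{eq:index} shows that the corresponding index is
\[
48N\kappa(A)-2(N^2-1).
\]
On $P$ with cylindrical ends attached, the kernel and cokernel of $d^*\oplus d^+$ consist of square integrable harmonic forms. These inject into $H^*(P;\mathbb V)=0$, so $P$ contributes zero to the index. By additivity, the displayed number equals $12\ind A$.
\end{proof}

We also need irreducibility that is uniform in the perturbation.

\begin{lemma}\label{lem:irreducible}
For every $c>0$ there is an $L>0$ such that every connection on $[0,L]\times Y$ with first Chern class $w|_Y$ and energy at most $c$ is irreducible.
\end{lemma}

\begin{proof}
Otherwise, restriction to suitable slices gives reducible connections $\alpha_\nu$ on $Y$ with $\|F_{\alpha_\nu}\|_{L^2(Y)}\to0$. Each has a parallel section of the adjoint bundle of pointwise norm one. Since $Y$ has dimension three, Uhlenbeck's theorem \cite{Uhl82} applies. After gauge transformations, a subsequence converges weakly in $L^2_1$ to a projectively flat connection. A subsequence of the parallel sections converges to a parallel section of norm one. This contradicts Lemma \ref{lem:flat}.
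\end{proof}

We are now ready to add the fishtails to the energy count.

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
By Theorem \ref{thm:moishezon}(a), we may replace the given fiber neighborhoods by disjoint essential fishtail neighborhoods $W_1,\dots,W_m$, where $m$ is the sum of their Euler characteristics. We must prove that $\sum_i\delta(Z_i)+m\leq e(X)$. By Theorem \ref{thm:main}, we may assume that $m\geq1$.

Let $f_j\in\Lambda$ be the fiber class of $W_j$, and put $f_0:=f$. All of these classes are nonzero and have square zero. For a large prime $N$, Lemma \ref{lem:choice} gives a class $w$ that satisfies the hypotheses of Proposition \ref{prop:nonvanishing}, restricts modulo $N$ to the class $v_N$ of Lemma \ref{lem:ale} on each $Z_i$, and has $w\cdot f_j\not\equiv0\pmod N$ for all $j$.

Identify the interior of $W_j$ with $W_j^+$. Choose $L$ so that Lemma \ref{lem:irreducible} holds for every $W_j$ with $c=\kappa_N+1$, and put $K_j:=W_j\cup([0,L]\times Y)\subset W_j^+$. By \ref{fact:ends} and Lemma \ref{lem:flat}, there are perturbations $\omega_j$ supported in $K_j$ such that every solution on $W_j^+$ of energy at most $\kappa_N+1$ has nonnegative index. We take them so small that $\omega:=\sum_j\omega_j$ satisfies $\|V_\omega(A)\|_{L^2}^2\leq4\pi^2$ for all $A$. By \eqref{eq:energy} and Lemma \ref{lem:fishtail_index}, every solution $B$ on $W_j^+$ with first Chern class $w$ and energy at most $\kappa_N+1$ satisfies
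\begin{equation}\label{eq:fishtail_energy}
\En(B)\geq\kappa(B)\geq\frac{N^2-1}{24N}.
\end{equation}

Choose metrics $g_\nu$ on $X$ as in the proof of Theorem \ref{thm:main}, with the additional requirement that $g_\nu$ agrees with the metric of $W_j^+$ on $W_j\cup([0,L+\nu]\times Y)$ for every $j$. Choose the connections on the determinant so that they, too, agree with fixed ones on these sets.

For $0\leq s\leq1$, every solution for $(g_\nu,s\omega)$ with first Chern class $w$ and charge at most $\kappa_N$ has energy at most $\kappa_N+1$, by \eqref{eq:energy}. It is therefore irreducible, by the choice of $L$. Proposition \ref{prop:nonvanishing} and Lemma \ref{lem:existence} now provide such a solution $A_\nu$ for $(g_\nu,\omega)$.

By \ref{fact:compact}, a subsequence converges to an instanton on each $M_i$ and to a solution of the perturbed equation on each $W_j^+$. The energies of these limits add up to at most $\kappa_N+1$. Lemma \ref{lem:ale} and \eqref{eq:fishtail_energy} give
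\[
\frac N{24}\sum_i\delta(Z_i)-\frac1N\sum_iC_{Z_i}+m\,\frac{N^2-1}{24N}\leq\frac{N^2-1}{24N}\,e(X)+1.
\]
Dividing by $N$ and letting $N\to\infty$ finishes the proof.
\end{proof}

\section{Proof of Corollary \ref{cor:count}}\label{sec:count}

A tubular neighborhood of a $(-2)$-sphere is an $A_1$ plumbing, with $\delta=3/2$. A fishtail neighborhood has Euler characteristic $1$. The upper bounds therefore follow from Theorems \ref{thm:main} and \ref{thm:fibers}.

To see that they are attained, let $\widetilde\Sigma\to\Sigma$ be a double cover branched at $2\chi$ points, with covering involution $\iota$. Let $T$ be an elliptic curve. The quotient $(\widetilde\Sigma\times T)/(\iota,-1)$ has $8\chi$ nodes. Its minimal resolution is an elliptic surface over $\Sigma$ whose singular fibers are $2\chi$ fibers of type $I_0^*$, each with Euler characteristic $6$. Perform logarithmic transformations on regular fibers, with the multiplicities of the multiple fibers of $X$. By Theorem \ref{thm:moishezon}(b), the result is diffeomorphic to $X$.

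This surface contains $8\chi=2e(X)/3$ disjoint $(-2)$-curves, namely the exceptional curves of the nodes. By Theorem \ref{thm:moishezon}(a), the neighborhoods of its $I_0^*$ fibers contain $12\chi=e(X)$ disjoint fishtail neighborhoods. These are essential, since the fiber class of a K\"ahler elliptic surface is not torsion. This completes the proof.

\begin{remark}\label{rmk:hypotheses}
Neither essentiality nor the condition on $X$ can simply be dropped from Corollary \ref{cor:count}(b). A Whitney sphere in a ball, with a positive double point, has a fishtail neighborhood. Hence every $4$-manifold contains arbitrarily many disjoint inessential fishtail neighborhoods. The rational surface $E(1)$ contains arbitrarily many disjoint embedded spheres in a nonzero class of square zero, namely the fibers of a ruling. Taking the connected sum of each with a small Whitney sphere gives arbitrarily many disjoint essential fishtail neighborhoods.
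\end{remark}

\end{document}
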